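\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introvariety}{Theorem~\ref{thm:variety}}
\newtheorem*{introstack}{Theorem~\ref{thm:stack}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathrm{D}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
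\newcommand{\id}{\mathrm{id}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}

\title[Saturated dg categories and smooth varieties]{Saturated dg categories embed into\\ derived categories of smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08; Secondary 14A22, 14A20, 16E45}
\keywords{Differential graded category, Derived category, Geometric realization, Algebraic stack, Finiteness obstruction}

\begin{document}

\begin{abstract}
We prove that every smooth and proper dg category over a field of characteristic zero embeds fully faithfully into the bounded derived category of coherent sheaves on a smooth, quasi-projective, rational variety. Thus Orlov's realization problem has a positive solution once the variety is allowed to be non-proper. The same is true over every field which is not algebraic over a finite field. Over an arbitrary field, it is true with the variety replaced by the stack quotient of a smooth, quasi-projective variety by a two-dimensional torus.
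\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A differential graded (dg) algebra over a field $k$ is \emph{proper} if its total cohomology has finite dimension, and \emph{smooth} if it is perfect as a bimodule over itself. The categories of perfect modules over smooth and proper dg algebras are called \emph{saturated} dg categories. They are the basic objects of noncommutative algebraic geometry. The motivating example is the category $\Perf(X)=\D^{\mathrm b}(\Coh X)$ of a smooth, projective variety $X$, but the definition makes no reference to commutative rings.

Orlov calls a dg category \emph{geometric} if it is an admissible subcategory of $\Perf(X)$ for some smooth, projective $X$, and he asks whether every saturated dg category is geometric \cite[Question~4.4]{Orl16}. For a saturated subcategory of such a category, admissibility is automatic. The question is therefore whether every saturated dg category admits a fully faithful functor to the derived category of a smooth, projective variety.

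Positive answers have been obtained for special classes of categories. Orlov showed that geometric categories are stable under gluing \cite{Orl16}, and treated finite-dimensional dg algebras \cite{Orl20}. Bergh, Lunts and Schn\"urer treated smooth, proper Deligne--Mumford stacks in characteristic zero and smooth, projective, tame stacks over any field \cite{BLS16}. Raedschelders and Stevenson treated connective dg algebras \cite{RS22}, and Efimov treated phantom categories \cite{Efi23}. Each of these results starts from extra information about the category, such as a space, a radical filtration, or a decomposition of the class of the diagonal.

Our main theorem requires no such information. In exchange, the variety is allowed to be open.

\begin{introvariety}
Let $k$ be a field which is not algebraic over a finite field, for instance a field of characteristic zero. Every smooth and proper dg category over $k$ is quasi-equivalent to a full dg subcategory of $\D^{\mathrm b}(\Coh Y)$ for some smooth, quasi-projective, rational variety $Y$ over $k$.
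\end{introvariety}

Equivalently, every smooth and proper dg algebra over $k$ is the derived endomorphism algebra of a bounded complex of vector bundles on a smooth variety. The varieties that occur are very special. Each is an iterated projective bundle over one fixed surface, obtained from $\PP^2$ by blowing up nine points on a cubic curve and removing the strict transform of the cubic.

The assumption on $k$ is used only to construct this surface. It disappears if we allow stacks.

\begin{introstack}
Let $k$ be an arbitrary field. Every smooth and proper dg category over $k$ is quasi-equivalent to a full dg subcategory of $\D^{\mathrm b}(\Coh [Y/\Gm^2])$ for some smooth, quasi-projective variety $Y$ over $k$ with an action of $\Gm^2$.
\end{introstack}

This complements the results of \cite{BLS16}. The proper stacks considered there yield no categories beyond those found on projective varieties, whereas quotients of open varieties by a torus already contain all saturated dg categories. Neither of our theorems uses resolution of singularities. In particular, they apply to smooth, proper, non-projective schemes in positive characteristic, whose geometricity is left open in \cite{BLS16}, and the field may be imperfect.

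Both results are special cases of Theorem~\ref{thm:general}, which embeds the category of all modules with finite-dimensional cohomology over any dg algebra of finite type.

These results do not decide Orlov's question in its original form. The complexes we construct need not have proper support, and then the embedding is not admissible. In characteristic zero this is the only difference between the two problems; see Proposition~\ref{prop:admissible}. We also do not know whether Theorem~\ref{thm:variety} holds over finite fields.

\subsection{Outline}
By a theorem of To\"en and Vaqui\'e \cite{TV07}, a smooth and proper dg algebra $A$ is a retract of a dg algebra built from finitely many cells. Efimov discovered that, as in Wall's theory of finitely dominated spaces, there is a K-theoretic obstruction to removing the word ``retract''. It is given by the class of the diagonal bimodule, and if it vanishes, then $A$ is geometric \cite{Efi23}. It vanishes for the polynomial algebra $A[u]$ whatever $A$ is, just as Wall's obstruction vanishes after taking the product with a circle. However, passing from $A$ to $A[u]$ is not fully faithful. If $u$ acts by zero on $M$ and $M'$, then
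\[
\Hom_{A[u]}(M,M')\cong\Hom_A(M,M')\oplus\Hom_A(M,M')[-1].
\]

Our idea is to work over a base $U$ and to let $u$ take values in a perfect complex $L$ on $U$. The obstruction still vanishes provided that $[L]=[\OO_U]$ in $K_0(U)$. The two summands above get tensored with $\RG(U,\OO_U)$ and $\RG(U,L^\vee)$, respectively. So we need
\begin{equation}\label{eq:base}
\RG(U,\OO_U)=k,\qquad \RG(U,L^\vee)=0,\qquad [L]=[\OO_U]\ \text{ in }K_0(U).
\end{equation}
On a proper variety these conditions are contradictory, since the Euler characteristic factors through $K_0$. On an open variety they can be satisfied.

Section~\ref{sec:prelim} collects conventions and standard facts. In Section~\ref{sec:gluing} we prove a relative form of Orlov's gluing construction. In Section~\ref{sec:realizable} we use it to realize categories of modules on iterated projective bundles over $U$. For $U=\Spec k$, the results of that section are essentially contained in \cite{Efi23} and \cite{Orl16}. We need them over a base, and we give direct proofs. Two pairs $(U,L)$ satisfying \eqref{eq:base} are constructed in Section~\ref{sec:bases}, and the main theorems are deduced in Section~\ref{sec:main}. Appendix~\ref{sec:appendix} discusses admissibility.

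\section{Preliminaries}\label{sec:prelim}

We fix a field $k$. We regard pretriangulated dg categories as $k$-linear stable $\infty$-categories \cite{Coh13}. All functors are derived, all limits and colimits are homotopy limits and colimits, and $\Hom$ denotes the complex of morphisms.

\subsection{Torus quotients and towers}
A \emph{torus quotient} is a stack $X=[X'/T]$, where $X'$ is a smooth, connected, quasi-projective scheme over $k$ and $T$ is a split torus acting on $X'$. The trivial torus is allowed, and it is the only one needed for Theorem~\ref{thm:variety}.

We write $\D(X)$ for the derived category of quasi-coherent complexes on $X$. It is compactly generated, and its compact objects are the perfect complexes \cite{HR17}. In particular, $\RG(X,-)$ preserves colimits. The stack $X$ has the resolution property \cite{Tho87}, so every perfect complex is represented by a bounded complex of vector bundles, and $\Perf(X)=\D^{\mathrm b}(\Coh X)$. We write $K_0(X)$ for the Grothendieck group of $\Perf(X)$.

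A \emph{tower} over $X$ is a morphism $Y\to X$ which is a composition of finitely many projective bundles $\PP(V)=\Proj\Sym V$, with each $V$ a non-zero vector bundle. Then $Y$ is again a torus quotient, for the same torus.

\begin{lemma}\label{lem:tower}
Let $\pi\colon Y\to X$ be a tower.
\begin{enumerate}
\item The functor $\pi_*$ preserves colimits and perfect complexes, and satisfies the projection formula. The functor $\pi^*$ is fully faithful.
\item The functor $\pi^*\colon\Perf(X)\to\Perf(Y)$ has a left adjoint.
\item If $G\in\D(Y)$ and $\pi_*(P\otimes G)$ is perfect for all $P\in\Perf(Y)$, then $G$ is perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is standard. The adjoint in (b) is $P\mapsto(\pi_*(P^\vee))^\vee$. We prove (c) by induction on the length of the tower. Factor $\pi$ as $\rho\colon Y=\PP(V)\to Y_1$ followed by a shorter tower. By the projection formula and the induction hypothesis, each $\rho_*(G(-j))$ is perfect. Beilinson's resolution of the diagonal exhibits $G$ as an iterated extension of shifts of the complexes $\rho^*\rho_*(G(-j))\otimes\Omega^j_\rho(j)$ for $0\le j<\operatorname{rk}V$. Hence $G$ is perfect.
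\end{proof}

\subsection{Linear categories}
Fix a torus quotient $U$. A \emph{$U$-linear category} is a compactly generated stable $\infty$-category with an action of $\D(U)$ that preserves colimits in each variable. A \emph{$U$-linear functor} is a colimit preserving functor of $\D(U)$-modules. For objects $c,m$ of a $U$-linear category, the complex $\sHom_U(c,m)\in\D(U)$ is defined by
\[
\Hom(W,\sHom_U(c,m))=\Hom(W\otimes c,m),\qquad W\in\D(U).
\]
Fully faithful $U$-linear functors preserve these complexes. Suppose that $c$ is compact. Since $\D(U)$ is generated by objects that are compact and dualizable, $Z\otimes c$ is compact for all $Z\in\Perf(U)$, and $\sHom_U(c,-)$ is a $U$-linear functor, naturally in $c$; see \cite[Chapter~1, \S9]{GR17}. For example, if $f\colon Y\to U$ is a tower, then $\D(Y)$ is $U$-linear and $\sHom_U(P,G)=f_*(P^\vee\otimes G)$ for $P\in\Perf(Y)$.

A full subcategory of a $U$-linear category $\cC$ is called \emph{closed} if it has the form
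\[
\cK^\perp=\{m\in\cC\mid \sHom_U(K,m)=0\text{ for all }K\in\cK\}
\]
for some set $\cK$ of compact objects.

\begin{lemma}\label{lem:closed}
A closed subcategory $\cK^\perp\subset\cC$ is a $U$-linear category. The inclusion is $U$-linear and has a left adjoint $q$ with the following properties.
\begin{enumerate}
\item For $c\in\cC$ and $m\in\cK^\perp$, the unit $c\to qc$ induces an isomorphism $\sHom_U(qc,m)\cong\sHom_U(c,m)$. Moreover, $q(W\otimes c)\cong W\otimes qc$ for $W\in\D(U)$.
\item If $c$ is compact, then $qc$ is compact in $\cK^\perp$. The objects isomorphic to $qc$ for some compact $c$ form a triangulated subcategory.
\item If $c$ and $c'$ are compact, then every morphism $qc\to qc'$ is, up to an isomorphism of its target, of the form $q(\gamma)$ for some $\gamma\colon c\to c''$ with $c''$ compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS$ be the localizing subcategory generated by the compact objects $Z\otimes K$ with $Z\in\Perf(U)$ and $K\in\cK$. Its right orthogonal is $\cK^\perp$, so $q$ exists, identifies $\cC/\cS$ with $\cK^\perp$, and the cone of $c\to qc$ lies in $\cS$. Both $\cS$ and $\cK^\perp$ are stable under colimits and under the action of $\D(U)$. This gives (a). By \cite[Theorem~2.1]{Nee92}, the functor $q$ takes compact objects to a set of compact generators, and induces a fully faithful functor on the Verdier quotient $\cC^{\mathrm c}/\cS^{\mathrm c}$ of the categories of compact objects. This gives (b), and (c) follows from the calculus of fractions.
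\end{proof}

\subsection{Algebras and cells}
An \emph{algebra on $U$} is an associative algebra object $R$ of $\D(U)$. Its left modules form a $U$-linear category $\Mod(R)$, with compact generators $R\otimes Z$ for $Z\in\Perf(U)$. The underlying complex of a module $M$ is denoted by $|M|=\sHom_U(R,M)$. A dg algebra $A$ over $k$ gives the algebra $A_U=A\otimes_k\OO_U$ on $U$. We use two standard facts.

First, a pushout of algebras induces, via restriction of scalars, a $U$-linear equivalence
\begin{equation}\label{eq:pushout}
\Mod(R_1\sqcup_{R_0}R_2)\simeq\Mod(R_1)\times_{\Mod(R_0)}\Mod(R_2).
\end{equation}
Indeed, $\Mod(-)$ takes pushouts of algebras to pushouts of presentable categories \cite[\S4.8.5]{Lur17}, and these are computed as fibre products along the right adjoints.

Second, the forgetful functor from algebras under $R$ to $R$-bimodules has a left adjoint, the tensor algebra $\T_R(N)=\bigoplus_{n\ge0}N^{\otimes_Rn}$. The category $\Mod(\T_R(N))$ is the category of pairs $(M,\theta)$, where $M\in\Mod(R)$ and $\theta\colon N\otimes_RM\to M$ is a morphism of $R$-modules. In particular, there are triangles
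\begin{equation}\label{eq:tensor}
\Hom_{\T_R(N)}((M,\theta),(M',\theta'))\to\Hom_R(M,M')\to\Hom_R(N\otimes_RM,M').
\end{equation}
For $R=\OO_U$ we omit the subscript of $\T$.

Let $Z\in\Perf(U)$ and let $z\colon Z\to R$ be a morphism in $\D(U)$. It induces a morphism of algebras $\T(Z)\to R$, and the zero map induces $\T(Z)\to\OO_U$. We say that the algebra
\[
R\sqcup_{\T(Z)}\OO_U
\]
is obtained from $R$ by \emph{attaching a cell} along $z$. By the two facts above, its category of modules is the category of $R$-modules $M$ together with a nullhomotopy of the action map $Z\otimes|M|\to|M|$.

An $R$-bimodule is \emph{free} if it has the form $R\otimes Z\otimes R$ with $Z\in\Perf(U)$. It is \emph{finite} if it lies in the strictly full triangulated subcategory generated by the free bimodules. We do not close this subcategory under direct summands.

\begin{lemma}\label{lem:cells}
Let $N_0\to N$ be a morphism of $R$-bimodules with finite cone. Then $\T_R(N)$ is obtained from $\T_R(N_0)$ by attaching finitely many cells.
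\end{lemma}

\begin{proof}
Shifts of free bimodules are free, so the cone is an iterated extension of free bimodules. Hence the morphism factors as $N_0\to N_1\to\dots\to N_m=N$, where $N_j$ is the cone of a morphism $R\otimes Z_j\otimes R\to N_{j-1}$ with $Z_j$ perfect. The functor $\T_R$ preserves pushouts and takes $R\otimes Z_j\otimes R$ to the coproduct $R\sqcup\T(Z_j)$. Therefore $\T_R(N_j)\cong\T_R(N_{j-1})\sqcup_{\T(Z_j)}\OO_U$.
\end{proof}

A dg algebra over $k$ is a \emph{finite cell algebra} if it is freely generated, as a graded algebra, by homogeneous elements $x_1,\dots,x_n$ such that $dx_j$ lies in the subalgebra generated by $x_1,\dots,x_{j-1}$. Such an algebra is obtained from $k$ by attaching $n$ cells. A dg algebra is \emph{of finite type} if it is a retract, up to homotopy, of a finite cell algebra. We need the following results of To\"en and Vaqui\'e. As usual, a proper dg category is required to have a compact generator.

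\begin{theorem}[{\cite[Proposition~2.2, Corollary~2.13, Proposition~2.14]{TV07}}]\label{thm:TV}
Every smooth and proper dg category is Morita equivalent to a dg algebra of finite type. Every dg algebra of finite type is smooth.
\end{theorem}

\section{Gluing on towers}\label{sec:gluing}

In this section, we show that the category obtained by gluing $\D(U)$ to the derived category of a tower embeds into the derived category of a longer tower. The use of projective bundles for this purpose goes back to Orlov \cite{Orl16}. The first lemma is a variant of a result of Eisenbud and Schreyer on direct images of vector bundles \cite{ES08}.

\begin{lemma}\label{lem:line}
Let $Y$ be a torus quotient and $F\in\Perf(Y)$. There exist a tower $\pi\colon Y'\to Y$ and a shift $\Lambda$ of a line bundle on $Y'$ such that $\pi_*\Lambda=0$ and $\pi_*(\Lambda^\vee)\cong F^\vee$.
\end{lemma}

\begin{proof}
Represent $F^\vee$ by a complex of vector bundles $E=(E^a\to\dots\to E^b)$. Suppose that $a<b$. On $Y\times\PP^1$, enlarge $E\boxtimes\OO$ to a complex $E'$ by adding the summand $E^b\boxtimes\OO(-1)^{\oplus2}$ in degree $b-1$. The differential on this summand is induced by the standard surjection $\OO(-1)^{\oplus2}\to\OO$. Then $E\boxtimes\OO$ is a subcomplex of $E'$, and the quotient has vanishing direct image on $Y$. So $E'$ has direct image $E$. The last differential of $E'$ is surjective, so $E'$ is quasi-isomorphic to a complex of vector bundles in degrees $a,\dots,b-1$.

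Repeating this step, we obtain a vector bundle $V$ on some $Y\times(\PP^1)^m$ whose direct image on $Y$ is $F^\vee[a]$. We may assume that $V$ has rank at least two, by replacing it with $(V\boxtimes\OO)\oplus(\OO\boxtimes\OO(-1))^{\oplus2}$ on the product with one more projective line. Let $Y'=\PP(V)$. On $Y\times(\PP^1)^m$, the direct images of $\OO_{Y'}(1)$ and $\OO_{Y'}(-1)$ are $V$ and $0$. Hence $\Lambda=\OO_{Y'}(-1)[a]$ has the required properties.
\end{proof}

Let $f\colon Y\to U$ be a tower and $F\in\Perf(Y)$. We denote by $\cG(F)$ the category of triples
\[
(W,G,\varphi),\qquad W\in\D(U),\quad G\in\D(Y),\quad \varphi\colon f^*W\otimes F\to G.
\]
Colimits and the action of $\D(U)$ are computed componentwise. Put
\[
j(G)=(0,G,0),\qquad s(W)=(W,0,0),\qquad e=(\OO_U,F,\id).
\]
The functors $j$ and $s$ are fully faithful. For $x=(W,G,\varphi)$ there is a triangle $j(G)\to x\to s(W)$, and
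\begin{equation}\label{eq:corep}
\sHom_U(e,x)=W,\qquad \sHom_U(j(G'),x)=\sHom_U(G',G).
\end{equation}
Thus $\cG(F)$ is a $U$-linear category. It is compactly generated by the objects $Z\otimes e$ and $j(P)$ with $Z$ and $P$ perfect, and hence also by the objects $s(Z)$ and $j(P)$.

\begin{proposition}\label{prop:gluing}
There exist a tower $Y'\to U$ and a fully faithful $U$-linear functor $\Psi\colon\cG(F)\to\D(Y')$ which preserves compact objects and whose essential image is closed.
\end{proposition}

\begin{proof}
Take $\pi\colon Y'\to Y$ and $\Lambda$ as in Lemma~\ref{lem:line}, and put $g=f\pi$. The isomorphism $F^\vee\cong\pi_*(\Lambda^\vee)$ corresponds to a morphism $\pi^*F^\vee\to\Lambda^\vee$. Let $\eta\colon\Lambda\to\pi^*F$ be its dual. By construction,
\begin{equation}\label{eq:eta}
\pi_*(\cone(\eta)^\vee)=0.
\end{equation}
Define a $U$-linear functor by
\[
\Psi(W,G,\varphi)=\cone\bigl(g^*W\otimes\Lambda\xrightarrow{\ \eta\ }\pi^*(f^*W\otimes F)\xrightarrow{\ \varphi\ }\pi^*G\bigr).
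\]
We have $\Psi j(G)=\pi^*G$ and $\Psi s(W)=g^*W\otimes\Lambda[1]$, so $\Psi$ preserves compact objects.

It suffices to check full faithfulness on objects of the form $j(G)$ and $s(W)$. The functors $\Psi j$ and $\Psi s$ are fully faithful by Lemma~\ref{lem:tower}(a). We have $\Hom(j(G),s(W))=0$, and likewise
\[
\Hom(\pi^*G,g^*W\otimes\Lambda)=\Hom(G,f^*W\otimes\pi_*\Lambda)=0.
\]
It remains to consider morphisms from $s(W)$ to $j(G)$. By the triangle $j(f^*W\otimes F)\to W\otimes e\to s(W)$, we may replace $s(W)$ by $W\otimes e$. Now $\Hom(W\otimes e,j(G))=0$ by \eqref{eq:corep}, and by \eqref{eq:eta} we also have
\[
\Hom(g^*W\otimes\cone(\eta),\pi^*G)=\Hom\bigl(f^*W,\pi_*(\cone(\eta)^\vee)\otimes G\bigr)=0.
\]
So $\Psi$ is fully faithful.

Its essential image $\cT$ is the localizing subcategory generated by
\[
\cT_1=g^*\Perf(U)\otimes\Lambda\qquad\text{and}\qquad\cT_2=\pi^*\Perf(Y).
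\]
Let $\cK\subset\Perf(Y')$ be the left orthogonal of $\cT_1\cup\cT_2$. It is stable under the action of $\Perf(U)$, so $\cK^\perp$ is its right orthogonal in the usual sense. Since $\cK$ consists of compact objects, $\cT\subset\cK^\perp$.

We claim that $\cT_1$, $\cT_2$ and $\cK$ generate $\Perf(Y')$. By Lemma~\ref{lem:tower}(b), the inclusions of $\cT_1$ and $\cT_2$ into $\Perf(Y')$ have left adjoints. Given $P\in\Perf(Y')$, let $P_1$ be the fibre of the unit $P\to T_1$ with $T_1\in\cT_1$, and let $P_2$ be the fibre of the unit $P_1\to T_2$ with $T_2\in\cT_2$. Then $P_2$ is left orthogonal to $\cT_2$. It is also left orthogonal to $\cT_1$, because $P_1$ and $T_2$ are. Hence $P_2\in\cK$, which proves the claim.

Finally, let $H\in\cK^\perp$. The right adjoint of $\Psi$ gives a triangle $H'\to H\to H''$ with $H'\in\cT$ and $H''$ right orthogonal to $\cT$. Since $H'$ and $H$ lie in $\cK^\perp$, so does $H''$. By the claim, $H''=0$. Therefore $\cT=\cK^\perp$.
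\end{proof}

\section{Realizable algebras}\label{sec:realizable}

We keep the torus quotient $U$ fixed. The aim of this section is Theorem~\ref{thm:realizable}.

\begin{definition}
An algebra $R$ on $U$ is \emph{realizable} if there exist a tower $Y\to U$, a fully faithful $U$-linear functor $\iota\colon\Mod(R)\to\D(Y)$ with closed essential image, and a complex $P\in\Perf(Y)$ such that $\sHom_U(P,\iota M)\cong|M|$ naturally in $M$.
\end{definition}

The algebra $\OO_U$ is realizable, with $Y=U$. In general, we write $q$ for the left adjoint of $\iota$. It has the properties listed in Lemma~\ref{lem:closed}. Both $qP$ and $R$ corepresent the functor $M\mapsto\RG(U,|M|)$, so $qP\cong R$.

\begin{lemma}\label{lem:realizable}
Let $R$ be realizable, with $\iota\colon\Mod(R)\to\D(Y)$ as above.
\begin{enumerate}
\item If $|M|$ is perfect, then $\iota M$ is perfect.
\item Let $t\colon\OO_U\to R$ be a global section. The modules on which $t$ acts invertibly are mapped by $\iota$ onto a closed subcategory of $\D(Y)$.
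\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P'\in\Perf(Y)$. The module $qP'$ is compact, so it lies in the thick subcategory generated by the modules $R\otimes Z$ with $Z$ perfect. The complexes $\sHom_U(R\otimes Z,M)=Z^\vee\otimes|M|$ are perfect. Hence so is $\sHom_U(qP',M)=\sHom_U(P',\iota M)$. Now apply Lemma~\ref{lem:tower}(c).

(b) The cone of right multiplication by $t$ on $R\cong qP$ is isomorphic to $qK$ for some $K\in\Perf(Y)$, by Lemma~\ref{lem:closed}(b). The section $t$ acts invertibly on $M$ if and only if $\sHom_U(K,\iota M)=0$.
\end{proof}

\begin{proposition}\label{prop:cell}
An algebra obtained from a realizable algebra by attaching a cell is realizable.
\end{proposition}

\begin{proof}
Let $R$ be realized by $(Y,\iota,P)$, and let $\cK^\perp$ be the essential image of $\iota$. Let $R'$ be obtained from $R$ by attaching a cell along $z\colon Z\to R$. The morphism $z$ extends to a morphism of left modules $R\otimes Z\to R$. Denote its cone by $C$. For $M\in\Mod(R)$ we obtain a triangle
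\[
\sHom_U(C,M)\to|M|\to Z^\vee\otimes|M|
\]
of $U$-linear functors of $M$, in which the second map is adjoint to the action of $z$. An $R'$-module is an $R$-module $M$ together with a nullhomotopy of the second map, or equivalently, with a section of the first. Hence $\Mod(R')$ is $U$-linearly equivalent to the category of triples $(W,M,\psi)$, where $W\in\D(U)$, $M\in\Mod(R)$, and $\psi\colon W\to\sHom_U(C,M)$ is a morphism whose composite with $\sHom_U(C,M)\to|M|$ is an isomorphism.

We have $R\cong qP$ and $R\otimes Z\cong q(Z\otimes P)$. By Lemma~\ref{lem:closed}(b) and (c), the morphism $R\to C$ is isomorphic to $q(\gamma)$ for some $\gamma\colon P\to F$ in $\Perf(Y)$. By Lemma~\ref{lem:closed}(a), the map $\sHom_U(C,M)\to|M|$ is then identified with
\[
\gamma^*\colon\sHom_U(F,\iota M)\to\sHom_U(P,\iota M).
\]
So $\Mod(R')$ is $U$-linearly equivalent to the full subcategory of $\cG(F)$ consisting of the objects $x=(W,G,\varphi)$ such that $G\in\cK^\perp$ and such that the composite
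\[
W\xrightarrow{\ \varphi\ }\sHom_U(F,G)\xrightarrow{\ \gamma^*\ }\sHom_U(P,G)
\]
is an isomorphism.

By \eqref{eq:corep}, the first condition says that $\sHom_U(j(K),x)=0$ for all $K\in\cK$. The second says that $\sHom_U(c,x)=0$, where $c$ is the cone of the composite $j(P)\to j(F)\to e$. The objects $j(K)$ and $c$ are compact. Thus $\Mod(R')$ is equivalent to a closed subcategory $\cK_1^\perp$ of $\cG(F)$. Under this equivalence, the underlying complex of $x$ is $\sHom_U(j(P),x)$.

Take $\Psi\colon\cG(F)\to\D(Y')$ as in Proposition~\ref{prop:gluing}, with essential image $\cK_2^\perp$. It maps $\cK_1^\perp$ onto the closed subcategory $(\Psi(\cK_1)\cup\cK_2)^\perp$ of $\D(Y')$. Together with the perfect complex $\Psi j(P)$, this realizes $R'$.
\end{proof}

The proof of the next proposition is an algebraic form of Mather's argument that the product of a finitely dominated space with a circle has finite homotopy type \cite{Mat65}.

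\begin{proposition}\label{prop:mather}
If $A$ is a dg algebra of finite type over $k$, then $A_U[t^{\pm1}]$ is realizable.
\end{proposition}

\begin{proof}
Choose a finite cell algebra $B$ and morphisms $i\colon A\to B$ and $r\colon B\to A$ with $ri\simeq\id_A$. Put $p=ir\colon B\to B$. The algebra $B_U$ is obtained from $\OO_U$ by attaching finitely many cells, so it is realizable by Proposition~\ref{prop:cell}.

Let $V\subset B$ be the span of the free generators $x_1,\dots,x_n$. The kernel of the multiplication $B\otimes B\to B$ is $B\otimes V\otimes B$ as a graded bimodule, and the order of the generators gives it a finite filtration by dg subbimodules with free quotients. Hence the diagonal bimodule of $B_U$ is finite. Let $N$ be obtained from it by extending the left module structure along $p$. This operation is exact and preserves free bimodules, so $N$ is finite. By Lemma~\ref{lem:cells} and Proposition~\ref{prop:cell}, the algebra $S=\T_{B_U}(N)$ is realizable.

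The functor $N\otimes_{B_U}-$ is left adjoint to the restriction of scalars $p^*=r^*i^*$. So $\Mod(S)$ is the category of pairs $(M,\theta)$ with $M\in\Mod(B_U)$ and $\theta\colon M\to r^*i^*M$. On underlying complexes, $\theta$ is the action of the section $1\otimes1$ of $N$. Let $\cC\subset\Mod(S)$ be the full subcategory where $\theta$ is an isomorphism. By Lemma~\ref{lem:realizable}(b), it suffices to find a $U$-linear equivalence $\cC\simeq\Mod(A_U[t^{\pm1}])$ which preserves underlying complexes.

Consider the category of quadruples
\[
M\in\Mod(B_U),\qquad M'\in\Mod(A_U),\qquad M\xrightarrow{\sim}r^*M',\qquad M'\xrightarrow{\sim}i^*M.
\]
Eliminating $M'$ by means of the second isomorphism identifies it with $\cC$. Eliminating $M$ by means of the first identifies it with the category of $A_U$-modules $M'$ equipped with an isomorphism $M'\to i^*r^*M'\cong M'$. This is $\Mod(A_U[t^{\pm1}])$. Both identifications are $U$-linear, and $|M|\cong|M'|$.
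\end{proof}

\begin{theorem}\label{thm:realizable}
Let $A$ be a dg algebra of finite type over $k$, and let $L\in\Perf(U)$ satisfy $[L]=[\OO_U]$ in $K_0(U)$. Then the algebra $\T_{A_U}(A_U\otimes L)$ is realizable.
\end{theorem}

\begin{proof}
Put $R=A_U$. Let $\cF$ be the triangulated category of finite $R$-bimodules, and let $\overline{\cF}$ be its closure under direct summands. By Thomason's classification of dense subcategories \cite[Theorem~2.1]{Tho97}, an object of $\overline{\cF}$ lies in $\cF$ if and only if its class lies in the image of $K_0(\cF)\to K_0(\overline{\cF})$.

The dg algebra $A$ is smooth by Theorem~\ref{thm:TV}, so its diagonal bimodule lies in the thick subcategory generated by $A\otimes_kA$. Therefore $Q\mapsto R\otimes Q=A\otimes_kQ$ is an exact functor $\Perf(U)\to\overline{\cF}$. The complex $Q=L\oplus\OO_U[1]$ has class zero. Hence $R\otimes Q$ has class zero in $K_0(\overline{\cF})$, and it is finite.

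Now $R\otimes Q$ is the cone of the zero morphism of bimodules $R\to R\otimes L$. This morphism induces
\[
R[u]=\T_R(R)\to\T_R(R\otimes L),\qquad u\mapsto0,
\]
which is a composition of finitely many cell attachments by Lemma~\ref{lem:cells}. Form its pushout along the morphism $R[u]\to R[t^{\pm1}]$ given by $u\mapsto t-1$. The resulting algebra
\[
S=R[t^{\pm1}]\sqcup_{R[u]}\T_R(R\otimes L)
\]
is obtained from $R[t^{\pm1}]$ by attaching finitely many cells. It is realizable by Propositions~\ref{prop:mather} and~\ref{prop:cell}.

Restriction of scalars identifies $\Mod(R[t^{\pm1}])$ with the full subcategory of $\Mod(R[u])$ on which $1+u$ acts invertibly. By \eqref{eq:pushout}, it therefore identifies $\Mod(S)$ with the full subcategory of $\Mod(\T_R(R\otimes L))$ on which $1+u$ acts invertibly. Since $u$ acts by zero, this is the whole category. So $\T_R(R\otimes L)$ is realizable.
\end{proof}

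\section{Acyclic complexes in the class of the structure sheaf}\label{sec:bases}

In this section, we construct two pairs $(U,L)$ satisfying \eqref{eq:base}. Both come from the following observation.

\begin{lemma}\label{lem:base}
Let $U$ be a torus quotient with $\RG(U,\OO_U)=k$. Suppose that $Z\in\Perf(U)$ satisfies $\RG(U,Z)\cong k$ and $[Z]=0$ in $K_0(U)$. Then there is a perfect complex $L$ on $U$ satisfying \eqref{eq:base}.
\end{lemma}

\begin{proof}
A non-zero element of $H^0(U,Z)$ gives a morphism $\OO_U\to Z$ which induces an isomorphism on $\RG$. Its fibre $J$ satisfies $\RG(U,J)=0$ and $[J]=[\OO_U]$. Take $L=J^\vee$.
\end{proof}

The surface in the next proposition is classical. Surfaces of this kind occur, for instance, in Sakai's study of discrete Painlev\'e equations \cite{Sak01}.

\begin{proposition}\label{prop:surface}
Suppose that $k$ is not algebraic over a finite field. Then there exist a smooth, quasi-projective, rational surface $U$ over $k$ and a perfect complex $L$ on $U$ satisfying \eqref{eq:base}.
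\end{proposition}

\begin{proof}
By assumption, $k^\times$ contains an element of infinite order, and hence infinitely many such elements. Let $E\subset\PP^2$ be the cubic $xyz=(x-y)^3$. It is geometrically integral and has a node with rational branches. So $\Pic^0(E)\cong k^\times$, and $a\mapsto\OO_E(a)$ is a bijection from the smooth rational points of $E$ to the line bundles of degree one. Choose eight distinct smooth rational points $a_1,\dots,a_8$. We can then choose a ninth one, distinct from these, such that
\[
\mathcal N=\OO_{\PP^2}(3)|_E\otimes\OO_E(-a_1-\dots-a_9)
\]
has infinite order in $\Pic^0(E)$.

Let $S$ be the blowup of $\PP^2$ in the nine points. We identify $E$ with its strict transform, whose normal bundle is $\mathcal N$, and we put $U=S\setminus E$. For $n\ge1$, the line bundle $\mathcal N^{\otimes n}$ is non-trivial and of degree zero on an integral curve of arithmetic genus one. Hence $\RG(E,\mathcal N^{\otimes n})=0$. The exact sequences
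\[
0\to\OO_S((n-1)E)\to\OO_S(nE)\to\mathcal N^{\otimes n}\to0
\]
now give
\[
\RG(U,\OO_U)=\operatorname*{colim}_n\RG(S,\OO_S(nE))=\RG(S,\OO_S)=k.
\]

The exceptional curve over $a_1$ meets $E$ in a single rational point. So it intersects $U$ in a closed subscheme $C\cong\Aff^1$. Let $v$ be the origin of $C$. The exact sequence $0\to\OO_C\to\OO_C\to\OO_v\to0$ shows that $[\OO_v]=0$ in $K_0(U)$. Apply Lemma~\ref{lem:base} with $Z=\OO_v$.
\end{proof}

\begin{proposition}\label{prop:stack}
Let $k$ be an arbitrary field. Then there exist a torus quotient $U=[U'/\Gm^2]$ over $k$ and a perfect complex $L$ on $U$ satisfying \eqref{eq:base}.
\end{proposition}

\begin{proof}
Let $T=\Gm^2$ act on $\PP^2\times\Aff^1$ by
\[
(\lambda,\mu)\cdot([x_0:x_1:x_2],y)=([\lambda x_0:x_1:\lambda^{-1}x_2],\mu y).
\]
Let $U'$ be the complement of the fixed point $o=([0:1:0],0)$, and let $U=[U'/T]$. Cohomology on $U$ is the $T$-invariant part of cohomology on $U'$.

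We have $\RG(\PP^2\times\Aff^1,\OO)=k[y]$, with invariant part $k$. The local cohomology of $\OO$ at $o$ is concentrated in degree three, where it has the basis
\[
(x_0/x_1)^{-a}(x_2/x_1)^{-b}y^{-c},\qquad a,b,c\ge1.
\]
The second factor of $T$ acts non-trivially on each basis element, so there are no invariants. Hence $\RG(U,\OO_U)=k$.

In the closed subscheme $\Pi=\{y=0\}$ of $U'$, consider the curves
\[
C_0=\{x_0x_2=0\},\qquad C_1=\{x_0x_2=x_1^2\}.
\]
They are cut out by invariant sections of the same equivariant line bundle $\OO_\Pi(2)$. So $[\OO_{C_0}]=[\OO_{C_1}]$ in $K_0(U)$. The curve $C_1$ is a complete conic, and $\RG(U,\OO_{C_1})=k$. Since $o$ has been removed, $C_0$ is a disjoint union of two affine lines, each with a non-trivial linear action of $T$. Thus $\RG(U,\OO_{C_0})=k^2$.

Both curves contain the fixed point $v=([1:0:0],0)$. Let $I_n$ be the kernel of $\OO_{C_n}\to\OO_v$ for $n=0,1$. Then $[I_0]=[I_1]$, while $\RG(U,I_0)=k$ and $\RG(U,I_1)=0$. Apply Lemma~\ref{lem:base} with $Z=I_0\oplus I_1[1]$.
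\end{proof}

\section{Embeddings of smooth and proper dg categories}\label{sec:main}

We now combine the two previous sections. For a dg algebra $A$ over $k$, we write $\D(A)$ for the derived category of left dg $A$-modules.

\begin{theorem}\label{thm:general}
Let $U$ be a torus quotient carrying a perfect complex $L$ which satisfies \eqref{eq:base}, and let $A$ be a dg algebra of finite type over $k$. Then there exist a tower $Y\to U$ and a fully faithful, colimit preserving, $k$-linear functor
\[
\Phi\colon\D(A)\to\D(Y)
\]
which takes every module with finite-dimensional total cohomology to a perfect complex.
\end{theorem}

\begin{proof}
Put $R=A_U$ and $S=\T_R(R\otimes L)$. Consider the colimit preserving functor
\[
\Theta\colon\D(A)\to\Mod(S),\qquad M\mapsto(M\otimes_k\OO_U,\,0).
\]
Let $M,M'\in\D(A)$ and $Z\in\Perf(U)$. By adjunction, and because $\RG(U,-)$ preserves colimits, we have
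\[
\Hom_R(M\otimes_kZ,\,M'\otimes_k\OO_U)\cong\Hom_A\bigl(M,\,M'\otimes_k\RG(U,Z^\vee)\bigr).
\]
So the triangle \eqref{eq:tensor} takes the form
\begin{multline*}
\Hom_S(\Theta M,\Theta M')\to\Hom_A\bigl(M,M'\otimes_k\RG(U,\OO_U)\bigr)\\
\to\Hom_A\bigl(M,M'\otimes_k\RG(U,L^\vee)\bigr).
\end{multline*}
By \eqref{eq:base}, the last term vanishes and the middle term is $\Hom_A(M,M')$. Hence the first map is an isomorphism. It is a left inverse of the map $\Hom_A(M,M')\to\Hom_S(\Theta M,\Theta M')$ induced by $\Theta$. So $\Theta$ is fully faithful.

Since $[L]=[\OO_U]$, Theorem~\ref{thm:realizable} provides a tower $Y\to U$ and a functor $\iota\colon\Mod(S)\to\D(Y)$ realizing $S$. The composite $\Phi=\iota\Theta$ is fully faithful and preserves colimits. If $M$ has finite-dimensional total cohomology, then $|\Theta M|=M\otimes_k\OO_U$ is perfect. Hence $\Phi M$ is perfect by Lemma~\ref{lem:realizable}(a).
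\end{proof}

\begin{theorem}\label{thm:variety}
Let $k$ be a field which is not algebraic over a finite field. Every smooth and proper dg category over $k$ is quasi-equivalent to a full dg subcategory of $\D^{\mathrm b}(\Coh Y)$ for some smooth, quasi-projective, rational variety $Y$ over $k$.
\end{theorem}

\begin{proof}
Let $\cA$ be a smooth and proper dg category. By Theorem~\ref{thm:TV} and the Yoneda embedding, there is a dg algebra $A$ of finite type such that $\cA$ is quasi-equivalent to a full subcategory of compact objects which generates $\D(A)$. Properness is Morita invariant, so $A$ is proper. Thus every compact $A$-module has finite-dimensional total cohomology.

Apply Theorem~\ref{thm:general} to the surface $U$ of Proposition~\ref{prop:surface}. The functor $\Phi$ embeds $\cA$ into $\Perf(Y)=\D^{\mathrm b}(\Coh Y)$. As a tower over $U$, the variety $Y$ is smooth, quasi-projective and rational.
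\end{proof}

\begin{theorem}\label{thm:stack}
Let $k$ be an arbitrary field. Every smooth and proper dg category over $k$ is quasi-equivalent to a full dg subcategory of $\D^{\mathrm b}(\Coh [Y/\Gm^2])$ for some smooth, quasi-projective variety $Y$ over $k$ with an action of $\Gm^2$.
\end{theorem}

\begin{proof}
Repeat the previous proof with the stack $U=[U'/\Gm^2]$ of Proposition~\ref{prop:stack}. A tower over $U$ has the form $[Y/\Gm^2]$, where $Y$ is an equivariant tower over $U'$.
\end{proof}

\appendix
\section{Admissible embeddings}\label{sec:appendix}

The following elementary proposition compares Theorem~\ref{thm:variety} with Orlov's question.

\begin{proposition}\label{prop:admissible}
Let $\cA$ be a saturated dg category over a field of characteristic zero. The following conditions are equivalent.
\begin{enumerate}
\item The category $\cA$ is geometric.
\item There is a smooth, quasi-projective scheme $Y$ such that $\cA$ is quasi-equivalent to an admissible subcategory of $\Perf(Y)$.
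\item There is a smooth, quasi-projective scheme $Y$ such that $\cA$ is quasi-equivalent to a full subcategory of $\Perf(Y)$ whose objects have proper support.
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (a) implies (b). Assume (b), and let $G$ be an object of $\cA\subset\Perf(Y)$. Since the inclusion has a right adjoint and $\cA$ is proper, $\Hom(G,F)$ has finite-dimensional total cohomology for every $F\in\Perf(Y)$. If the support of $G$ is not proper, then it contains a closed, integral, affine curve $C$. The total cohomology of
\[
\Hom(G,G\otimes\OO_C)=\RG\bigl(C,(G^\vee\otimes G)|_C\bigr)
\]
is an $\OO(C)$-module of positive rank, and so it has infinite dimension. This contradiction proves (c).

Assume (c). By Hironaka's theorem, $Y$ is open in a smooth, projective scheme $\overline Y$. Direct image along $Y\to\overline Y$ is fully faithful and takes perfect complexes with proper support to perfect complexes. Hence $\cA$ embeds into $\Perf(\overline Y)$. A saturated full subcategory of a proper category is admissible \cite[Section~3]{Orl16}, so (a) holds.
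\end{proof}

\end{document}
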